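\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cX}{\mathscr{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title[Equivariant resolution for varieties with spherical orbits]{Equivariant resolution of singularities for varieties with spherical orbits in odd characteristic}
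\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of odd characteristic. We prove that a $G$-variety whose general orbits are spherical of codimension at most three has a projective equivariant resolution of singularities. In arbitrary codimension, equivariant log resolution reduces to ordinary log resolution of the rational quotient, and smooth equivariant alterations always exist. No condition is imposed on the stabilizers, which may be non-reduced. The proof rests on a rigidity theorem: in odd characteristic, the equivariant automorphism group scheme of a spherical homogeneous space is diagonalizable.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group and $B\subset G$ a Borel subgroup. The \emph{complexity} of a $G$-variety $X$ is the codimension of a general $B$-orbit. A homogeneous space $G/H$, or the subgroup scheme $H$, is \emph{spherical} if $G/H$ has complexity zero. We say that $X$ \emph{has spherical orbits} if its general $G$-orbits are spherical; its complexity is then their codimension. Every torus action has this property. An \emph{equivariant resolution} of $X$ is a proper birational equivariant morphism to $X$ from a smooth $G$-variety.

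In characteristic zero, equivariant resolutions exist because resolution can be made functorial \cite{Kol07}. In positive characteristic, Cossart and Piltant resolved threefolds \cite{CP08,CP09}. Very recently, Perry and Schreieder \cite{PS26} sketched a proof of resolution in characteristic large with respect to the dimension, and they report an anonymous formalized proof in all characteristics. We use neither announcement. The existence of a resolution does not by itself give an equivariant one, and it is this passage that concerns us here.

For tori, the passage was made by Mart\'inez-N\'u\~nez \cite{MN26}. Using polyhedral divisors, he showed that a log resolution of the rational quotient leads to a toroidal model, and hence to an equivariant resolution in complexity at most three. For reductive groups in characteristic zero, one reduces to tori by the local structure theorem of Brion, Luna and Vust \cite{BLV86}. In characteristic $p$ that theorem only holds up to a finite, possibly inseparable, morphism \cite{Kno93}. Even in complexity zero, the equivariant resolutions in the literature concern particular classes, such as group embeddings \cite[Section 6.2]{BK05}, symmetric varieties \cite{DS99} and the spaces studied by Tange \cite{Tan12}.

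\subsection*{Main results.}
From now on, $k$ is an algebraically closed field of characteristic $p>2$, and $G$ is a connected reductive group over $k$.

\begin{theorem}\label{thm:main}
Every $G$-variety with spherical orbits and of complexity at most three admits a projective equivariant resolution of singularities.
\end{theorem}

The bound on the complexity comes only from the ordinary resolution problem for the quotient. The equivariant part of the problem is solved in every complexity by the next statement. An \emph{alteration} is a proper, dominant, generically finite morphism.

\begin{theorem}\label{thm:transfer}
Let $X$ be a $G$-variety with spherical orbits and $\Sigma\subsetneq X$ a closed $G$-stable subset. There exist a projective variety $Y_0$ with function field $k(X)^G$ and a closed subset $D_0\subsetneq Y_0$ with the following property. Let $\psi:Y\to Y_0$ be a projective alteration with $Y$ smooth, and let $D\supset\psi^{-1}(D_0)$ be a simple normal crossing divisor. Then there exist
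\begin{enumerate}
\item a smooth $G$-variety $X'$ and a projective equivariant alteration $\Psi:X'\to X$, with $k(X')=k(X)\otimes_{k(Y_0)}k(Y)$;
\item a $G$-stable simple normal crossing divisor $D'\supset\Psi^{-1}(\Sigma)$;
\item a log smooth $G$-invariant morphism $(X',D')\to(Y,D)$ such that the fibres of $X'\smallsetminus D'\to Y\smallsetminus D$ are $G$-orbits.
\end{enumerate}
In particular, if $\psi$ is birational, then $\Psi$ is an equivariant resolution.
\end{theorem}

Thus a projective log resolution theorem in dimension $c$ gives equivariant resolution in complexity $c$, for all groups $G$ at once and whatever the dimension of $X$. The following consequence is unconditional.

\begin{corollary}\label{cor:alt}
Every $G$-variety with spherical orbits, of any complexity, admits a projective, generically \'etale, equivariant alteration by a smooth $G$-variety.
\end{corollary}

The hypothesis $p\neq2$ enters only through the following rigidity theorem.

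\begin{theorem}\label{thm:rigid}
Let $H\subset N\subset G$ be closed subgroup schemes, with $H$ spherical in $G$ and normal in $N$. Then the group scheme $N/H$ is diagonalizable.
\end{theorem}

In characteristic zero this is due to Brion and Pauer \cite{BP87}. For reduced groups in characteristic $p$, Knop \cite[Section 6]{Kno91} proved it up to a finite $p$-group. Theorems \ref{thm:transfer} and \ref{thm:rigid} are both false for $p=2$ (Example \ref{ex:two}). We do not claim that our resolutions are isomorphisms over the smooth locus, and we do not treat non-spherical orbits.

\subsection*{Sketch of the proof.}
After a modification of $X$, the stabilizers of general points extend to a flat group scheme $\cH$ over $X$. This is in the spirit of Demazure's compactification by limits of stabilizers. Each fibre $\cH_x$ is spherical and is normal in the stabilizer $G_x$. Removing $\cH$ from the inertia of $[X/G]$ gives a stack $\cX$, and $X\to\cX$ is smooth however non-reduced $\cH$ may be. By Theorem \ref{thm:rigid}, the stabilizers of $\cX$ are diagonalizable. The slice theorem of Alper, Hall and Rydh then covers $\cX$ by \'etale charts $[Z/S]$, with $S$ a torus and $Z$ affine.

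These charts replace the local structure theorem. A priori, however, the quotient $Z/\!/S$ could be wildly ramified over $Y$. We prove that it is \'etale, using the fact that invariant valuations are determined by their values on $B$-eigenfunctions. It follows that $Z$ comes from a polyhedral divisor with simple normal crossing support. As in \cite{MN26}, we obtain a toroidal embedding, which can be resolved equivariantly.

\subsection*{Notation and conventions.}
Varieties are integral, separated and of finite type over $k$. Stabilizers are scheme-theoretic, and orbits carry their reduced structure. We fix a maximal torus $T\subset B$, and write $U$ and $U^-$ for the unipotent radicals of $B$ and of its opposite. Positive roots are those of $U$. The group $G(k)$ is generated by tori, whose groups of points are divisible, so it has no non-trivial finite quotient. By Rosenlicht's theorem, $X$ has spherical orbits if and only if $k(X)^B=k(X)^G$. The extension $k(X)/k(X)^G$ is always regular.

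\subsection*{Layout of the paper.}
Section \ref{sec:recall} collects what we need on spherical orbits and invariant valuations. In Section \ref{sec:rigid} we prove Theorem \ref{thm:rigid}. In Section \ref{sec:res} we construct the toroidal model and prove the other results. Section \ref{sec:ex} contains two examples and some open questions.

\section{Brief recall on varieties with spherical orbits}\label{sec:recall}

Lemmas \ref{lem:orbits} and \ref{lem:val} are standard in Luna--Vust theory \cite{Kno91,Tim11}. We include their proofs because we need valuations of rank two.

\subsection{Eigenfunctions and limits of spherical subgroups.}
By Sumihiro's theorem \cite{Sum74}, a normal $G$-variety is covered by $G$-stable open subsets which embed equivariantly in projective spaces of $G$-modules. We also use the following lifting property. Applied to $G\times\Gm$, it lifts homogeneous eigenfunctions on cones to homogeneous eigenfunctions.

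\begin{lemma}[{\cite[Theorem 1.1]{Kno91}}]\label{lem:lift}
Let $V'$ be a closed $G$-stable subvariety of an affine $G$-variety $V$. Every $B$-eigenvector of $k[V']$ has a power which is the restriction of a $B$-eigenvector of $k[V]$.
\end{lemma}

\begin{lemma}\label{lem:orbits}
If a normal $G$-variety $X$ has spherical orbits, then every orbit $O\subset X$ is spherical.
\end{lemma}

\begin{proof}
We may assume that $X$ is equivariantly embedded in a projective space. Let $R$ and $R'$ be the homogeneous coordinate rings of the closures of $X$ and $O$, and let $0\neq f\in k(O)^B$. The homogeneous $h\in R'$ with $fh\in R'$ span a non-zero $B$-stable ideal. Hence $f=h_1/h_2$ for homogeneous $B$-eigenvectors $h_i\in R'$ of the same degree and weight. For some $n>0$, the $h_i^n$ lift to homogeneous $B$-eigenvectors of $R$. Their ratio lies in $k(X)^B=k(X)^G$ and restricts to $f^n$ on $O$. Thus $f$ is constant, and $B$ has a dense orbit in $O$.
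\end{proof}

\begin{lemma}\label{lem:limit}
Let $X$ be a variety and $\cH\subset G\times X$ a closed subgroup scheme, flat over $X$. If $\cH_x$ is spherical for general $x\in X(k)$, then it is spherical for every $x\in X(k)$.
\end{lemma}

\begin{proof}
Pulling back to the normalization of a curve joining $x$ to a general point, we may assume that $X$ is a smooth curve. Then $(G\times X)/\cH$ is a scheme \cite[Th\'eor\`eme 4.C]{Ana73}. It is separated because $\cH$ is closed, and it is smooth over $X$ with fibres $G/\cH_x$. It is therefore a smooth $G$-variety with spherical orbits, and Lemma \ref{lem:orbits} applies.
\end{proof}

\subsection{Invariant valuations.}
Valuations are trivial on $k$ and may have any rank. A valuation $v$ of the function field of a $G$-variety is \emph{invariant} if $v(gf)=v(f)$ for all $f$ and all $g\in G(k)$.

\begin{lemma}\label{lem:val}
Two invariant valuations, with values in the same ordered group, which agree on all $B$-eigenfunctions are equal.
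\end{lemma}

\begin{proof}
Let $R$ be the homogeneous coordinate ring of an equivariantly embedded projective model, and fix a $B$-eigenvector $s\in R_1$. Given an invariant valuation $v$, put $v(f):=v(f/s^n)$ for $f\in R_n$. The map $g\mapsto v(gs/s)$ is a homomorphism from $G(k)$ to the value group. It takes finitely many values because $\dim R_1<\infty$, so it is zero. Hence $v$ is invariant on each $R_n$.

Let $0\neq f\in R_n$ with $n\geq1$. Let $C_1$ be the $G$-module generated by $f$, and $C=\bigoplus_j C_j$ the graded algebra generated by $C_1$. Then $v\geq jv(f)$ on $C_j$. The elements for which the inequality is strict span a $G$-stable homogeneous prime ideal $I$, and $f\notin I$. By Lemma \ref{lem:lift}, a power of a $B$-eigenvector of $(C/I)_1$ lifts to a $B$-eigenvector in some $C_j\smallsetminus I$. Consequently
\[
v(f)=\min\{v(h/s^{nj})/j \mid j\geq1,\ h\in C_j\text{ a $B$-eigenvector}\}.
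\]
The right-hand side involves only $B$-eigenfunctions.
\end{proof}

The next result will rule out wild ramification over the quotient.

\begin{proposition}\label{prop:hensel}
Let $X$ be a $G$-variety with spherical orbits, $K:=k(X)$ and $F:=K^G$. Let $K^h$ be the henselization of $K$ at an invariant valuation $v$. Then every finite separable extension $F'$ of $F$ contained in $K^h$ lies in the henselization of $F$. In particular, $F'/F$ is unramified at every coarsening of the valuation induced on $F'$.
\end{proposition}

\begin{proof}
Let $\bar v$ be the extension of $v$ to $K^{\mathrm{sep}}$ with decomposition field $K^h$. Let $F_1\supset F'$ be finite and Galois over $F$. Then $K_1:=K\otimes_FF_1$ is the function field of a $G$-variety, and $\mathrm{Gal}(K_1/K)=\mathrm{Gal}(F_1/F)$. The group $G(k)$ permutes the finitely many extensions of $v$ to $K_1$, so each of them is invariant.

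Expand a $B$-eigenfunction of $K_1$ in an $F$-basis of $F_1$. Its non-zero coordinates are eigenfunctions of $K$ of a common weight, so their ratios lie in $K^B=F$. Hence every $B$-eigenfunction of $K_1$ belongs to $F_1^*\cdot K^*$.

Suppose that $\gamma\in\mathrm{Gal}(F_1/F)$ fixes $\bar v|_{F_1}$. Then $\bar v$ and $\bar v\circ\gamma$ agree on $K$ and on $F_1$, hence on $K_1$ by Lemma \ref{lem:val}. So $\gamma$ lies in the decomposition group of $K_1/K$, and it fixes $K_1\cap K^h\supset F'$. Thus $F'$ lies in the decomposition field of $F_1/F$. The last assertion holds because the decomposition group of a valuation contains the inertia group of each coarsening.
\end{proof}

\section{Automorphisms of spherical homogeneous spaces}\label{sec:rigid}

In this section we prove Theorem \ref{thm:rigid}. We use the filtration underlying the horospherical contraction of Popov and Grosshans \cite{Pop86,Gro92}. It turns a unipotent automorphism, infinitesimal or not, into an invariant vector field, which we then restrict to an $\SL_2$-orbit.

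\begin{proof}[Proof of Theorem \ref{thm:rigid}]
\emph{Step 1: reduction to an operator on functions.} Put $A:=N/H$. By Chevalley's theorem, $N$ is the stabilizer of a line in a $G$-module, on which it acts by a character $\chi$. Let $N'$ and $H'$ be the graphs of $\chi$ and $\chi|_H$ in $G':=G\times\Gm$. Then $G'/N'$ is the orbit of a vector, so it is quasi-affine. So is $G'/H'$, which is an $A$-torsor over it. Moreover, $G'/H'$ is a $\Gm$-torsor over $G/H$, hence spherical. We may therefore assume that $G/H$ is quasi-affine.

The group scheme $A$ now acts faithfully on $R:=k[G/H]$, commuting with $G$. By sphericity, $R^U=\bigoplus_{\lambda\in\Gamma}kf_\lambda$, where $\Gamma$ is a monoid of dominant weights and $f_\lambda$ has weight $\lambda$. Let $A_0$ be the kernel of the action of $A$ on $R^U$. Then $A/A_0$ is diagonalizable, and we must show that $A_0$ is trivial.

Assume it is not. If $\mathrm{Lie}(A_0)\neq0$, let $d$ be the derivation of $R$ given by a non-zero element. Otherwise $A_0$ is \'etale, and we put $d:=a-1$ for some $a\neq1$ in $A_0(k)$. In both cases $d:R\to R$ is a non-zero $G$-linear map with
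\begin{equation}\label{eq:leibniz}
d(R^U)=0,\qquad d(ff')=f\,df'+f'\,df+\varepsilon\,df\,df',\qquad\varepsilon\in\{0,1\}.
\end{equation}

\emph{Step 2: the contraction.} Order the weight lattice totally, by an injective homomorphism to $\mathbb R$ which is positive on the positive roots. For $0\neq f\in R$, let $\tp(f)$ be the largest weight of the $G$-module generated by $f$. Let $R_{\leq\lambda}$ and $R_{<\lambda}$ be the submodules defined by $\tp\leq\lambda$ and $\tp<\lambda$. This filtration is multiplicative. Vectors of weight $\lambda$ in $R_{\leq\lambda}$ are fixed by $U$. Hence $M_\lambda:=R_{\leq\lambda}/R_{<\lambda}$ vanishes unless $\lambda\in\Gamma$, and in that case these vectors form the line $kf_\lambda$.

For $\lambda\in\Gamma$ and $f\in R_{\leq\lambda}$, define $\bar f\in k[G]$ by requiring the component of weight $\lambda$ of $g^{-1}f$ to be $\bar f(g)f_\lambda$. The map $f\mapsto\bar f$ is $G$-linear with kernel $R_{<\lambda}$, and
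\[
\bar f(gtu)=\lambda(t)^{-1}\bar f(g)\qquad(t\in T,\ u\in U^-).
\]
Normalize the $f_\lambda$ to take the value $1$ at a fixed point of the open $B$-orbit, so that $f_\lambda f_\mu=f_{\lambda+\mu}$. Then $f\mapsto\bar f$ identifies $M:=\bigoplus_\lambda M_\lambda$ with a subalgebra of $k[G]$. A non-zero element of $M_\lambda$ has non-zero restriction to $U$, since $UTU^-$ is dense in $G$. It follows that $\lambda-\mu$ is a sum of positive roots for every weight $\mu$ of $M_\lambda$.

\emph{Step 3: the leading term of $d$.} The submodule $d(R_{\leq\lambda})\subset R_{\leq\lambda}$ does not have the weight $\lambda$, because $d(R^U)=0$. So $\tp(f)-\tp(df)>0$ whenever $df\neq0$. We claim that these differences have a smallest element $\sigma$.

Let $df\neq0$ and $\mu:=\tp(df)$. The module generated by $df$ contains $f_\mu$. Hence the module generated by $f$ contains a vector $f'$ of weight $\mu$ with $df'=f_\mu$. We have
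\[
\tp(f')-\tp(df')=\tp(f')-\mu\leq\tp(f)-\tp(df),
\]
and the left-hand side is a sum of positive roots by Step 2. Only finitely many such sums lie below a given bound, which proves the claim.

Thus $d$ induces a non-zero $G$-linear map $\delta:M\to M$ with $\delta(M_\lambda)\subset M_{\lambda-\sigma}$. Since $\sigma>0$, \eqref{eq:leibniz} shows that $\delta$ is a derivation, and $\delta(\bar f_\lambda)=0$ for all $\lambda\in\Gamma$.

\emph{Step 4: $\delta$ is tangent to a root curve.} Choose a finitely generated, $G$-stable, graded subalgebra $M'\subset M$ with the same field of fractions. Evaluation at $1\in G$ is a point $x_0\in\Spec M'$, whose orbit $O$ is open. Elements of $M$ are regular on $O$, because $G\to O$ is faithfully flat. The derivation $\delta$ is a non-zero $G$-invariant rational vector field on $O$, so it is regular and vanishes nowhere.

Conjugation by $T$ on $G$ induces an action on $O$ fixing $x_0$. For this action $\xi:=\delta(x_0)$ is an eigenvector of non-zero weight, since $\sigma\neq0$. Let $\Phi$ be the set of positive roots $\alpha$ such that the root subgroup $U_\alpha$ does not fix $x_0$. As $U^-$ fixes $x_0$, the orbit $Bx_0$ is dense in $O$. The stabilizer of $x_0$ in $B$ contains its stabilizer in $T$ and the $U_\alpha$ with $\alpha>0$, $\alpha\notin\Phi$. Hence
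\begin{equation}\label{eq:dim}
\dim O\leq\dim Tx_0+|\Phi|.
\end{equation}
Conjugation fixes the smooth subvariety $Tx_0$ pointwise. For $\alpha\in\Phi$, it acts non-trivially on the smooth curve $U_\alpha x_0$, with $(\ker\alpha)^0$ acting trivially. So the tangent line to this curve at $x_0$ has as weight a non-zero rational multiple of $\alpha$. These weights are pairwise distinct. By \eqref{eq:dim}, the tangent space to $O$ at $x_0$ is the direct sum of these lines and of the tangent space to $Tx_0$. Therefore $\xi$ is tangent to $U_\alpha x_0$ for some $\alpha\in\Phi$.

\emph{Step 5: the computation for $\SL_2$.} Let $\varphi:\SL_2\to G$ be the homomorphism attached to $\alpha$. The vector field $\delta$ is tangent to the orbit $\varphi(\SL_2)x_0$ at $x_0$, hence everywhere along it. It therefore induces an $\SL_2$-equivariant derivation $\delta'$ of the algebra $\varphi^*M\subset k[\SL_2]$, and $\delta'\neq0$ because $\xi\neq0$.

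Let $y$ and $x$ be the upper and lower entries of the second column of a matrix in $\SL_2$. Then $\varphi^*M_\lambda$ consists of forms of degree $\langle\lambda,\alpha^\vee\rangle$ in $x,y$, and $\varphi^*\bar f_\lambda=x^{\langle\lambda,\alpha^\vee\rangle}$. Let $m$ be the greatest common divisor of these degrees. It is positive because $\delta'\neq0$. Put $z:=y/x$. The field of fractions of $\varphi^*M$ is $L(x^m)$, where $L\subset k(z)$ is its subfield of elements of degree zero. We have $\delta'(x^m)=0$. By equivariance, the field contains $y^m$, and $\delta'(y^m)=0$. Thus
\[
z^m\in L\qquad\text{and}\qquad\delta'(z^m)=0.
\]

The inclusion $L\subset k(z)$ defines a finite morphism from $\PP^1$ to a curve, whose fibres are permuted by $\SL_2(k)$. This group is doubly transitive on $\PP^1(k)$, so the morphism is bijective. Hence $L=k(z^q)$ for a power $q\geq1$ of $p$ dividing $m$, and necessarily $\delta'(z^q)\neq0$. Upper unipotent matrices fix $x$ and add a constant to $z^q$, so $\delta'(z^q)\in k(x^m)$. Comparing weights for the diagonal torus gives $\delta'(z^q)=cx^{-2q}$ with $c\in k^*$. Therefore $m/q$ divides $2$. On the other hand,
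\[
0=\delta'(z^m)=\frac mq\,z^{m-q}\,\delta'(z^q),
\]
so $p$ divides $m/q$. This contradicts $p\neq2$.
\end{proof}

\section{Equivariant resolution via toroidal embeddings}\label{sec:res}

\subsection{Toroidal embeddings.}
An open subset $X^\circ$ of a normal variety $X$ is a \emph{toroidal embedding} if, \'etale locally, it is the inclusion of the open torus in a toric variety \cite{KKMS73}. We allow self-intersections. We equip $X$ with the log structure $\mathscr M\subset\OO_X$, on the \'etale site, formed by the functions invertible on $X^\circ$. A morphism of toroidal embeddings is log smooth if and only if the pull-back map on logarithmic cotangent bundles is injective on every fibre \cite[Proposition 3.12]{Kat89}.

\begin{proposition}\label{prop:toroidal}
Let $X$ be a $G$-variety and $X^\circ\subset X$ a $G$-stable toroidal embedding. There is a projective, log \'etale, equivariant resolution $X'\to X$ which is an isomorphism over $X^\circ$, and for which $X'\smallsetminus X^\circ$ is a simple normal crossing divisor.
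\end{proposition}

\begin{proof}
By \cite[Theorem 5.10]{Niz06}, there is a coherent ideal $\mathscr J\subset\mathscr M$ whose log blow-up is smooth. This log blow-up is the normalized blow-up of $\mathscr J\OO_X$. It is log \'etale over $X$, and its boundary has normal crossings.

The action and the projection $G\times X\to X$ induce the same log structure on $G\times X$. Along $G\times\{x\}$, the quotient of this log structure by its units is a constant sheaf. The two pull-backs of $\mathscr J$ define locally constant subsheaves of it, which agree at $(1,x)$. Since $G$ is connected, they agree everywhere. Hence $\mathscr J\OO_X$ is $G$-stable, and the action lifts. Finally, blow up the closures of the strata of the boundary, in order of increasing dimension. These blow-ups are equivariant and log \'etale, and they make the crossings simple.
\end{proof}

\subsection{Prepared varieties.}

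\begin{definition}\label{def:prepared}
Let $Y$ be a smooth variety of dimension $c$, let $D$ be a simple normal crossing divisor on $Y$, and put $Y^\circ:=Y\smallsetminus D$. Let $X$ be a normal $G$-variety with a $G$-invariant morphism $\pi:X\to Y$ and a $G$-stable open subset $X^\circ$. We say that $X$ is \emph{prepared} over $(Y,D)$ if:
\begin{enumerate}
\item[(P1)] $\pi$ restricts to a smooth surjection $X^\circ\to Y^\circ$ whose fibres are spherical orbits;
\item[(P2)] every fibre of $\pi$ has dimension at most $\dim X-c$;
\item[(P3)] the inclusion $X^\circ\to X$ is affine, and $X^\circ$ is dense in every fibre of $\pi$ over $Y^\circ$;
\item[(P4)] the schematic closure $\cH\subset G\times X$ of the stabilizer group scheme of $X^\circ$ is flat over $X$.
\end{enumerate}
\end{definition}

By (P2) and (P3), a prime divisor of $X$ disjoint from $X^\circ$ either dominates $Y$ or lies over $D$. By (P4), the parts over $X^\circ$ of $\cH$, $\cH\times_X\cH$ and $G\times\cH$ are schematically dense. Hence $\cH$ is a subgroup scheme of the stabilizer group scheme of $X$, stable under conjugation by $G$. In particular, $\cH_x$ is normal in $G_x$ for every $x$.

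\begin{proposition}\label{prop:prepare}
Let $X$ and $\Sigma$ be as in Theorem \ref{thm:transfer}. There exist a projective model $Y_0$ of $k(X)^G$, a closed subset $D_0\subsetneq Y_0$, and a projective birational equivariant morphism $X_0\to X$ with a flat invariant morphism $X_0\to Y_0$, such that the following holds. For every $(Y,D)$ as in Theorem \ref{thm:transfer}, the normalization $X_Y$ of $X_0\times_{Y_0}Y$ is prepared over $(Y,D)$, with $X_Y^\circ$ disjoint from the preimage of $\Sigma$.
\end{proposition}

\begin{proof}
By Rosenlicht's theorem and the separability of $k(X)/k(X)^G$, there are a dense $G$-stable open subset $X^\circ\subset X\smallsetminus\Sigma$ and a smooth surjection $X^\circ\to Y_0^\circ$ onto a smooth affine variety, whose fibres are spherical orbits. Let $e$ be their dimension. We shall shrink $Y_0^\circ$ several times, keeping it affine, and shrink $X^\circ$ accordingly.

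Embed $G\subset\GL_n\subset\PP^{n^2}$, so that conjugation extends linearly. After shrinking, the closure in $\PP^{n^2}\times X^\circ$ of the stabilizer group scheme is flat over $X^\circ$. It defines an equivariant morphism from $X^\circ$ to a projective Hilbert scheme $\mathrm{Hilb}$. Let $Y_1$ be a projective compactification of $Y_0^\circ$. Take the closure of $X^\circ$ in $X\times Y_1\times\mathrm{Hilb}$, and let $X_1$ be its blow-up along the reduced complement of $X^\circ$. Then $X_1\to X$ is projective, birational and equivariant, and $X^\circ\to X_1$ is affine. Intersecting the pull-back of the universal family with $\GL_n\times X_1$ gives a flat closed extension of the stabilizer group scheme. By flatness it is the schematic closure. So (P4) holds on $X_1$, and it persists under the dominant base changes made below.

Shrink $Y_0^\circ$ so that the fibres of $X_1\smallsetminus X^\circ$ over it have dimension less than $e$. By \cite[Th\'eor\`eme 5.2.2]{RG71}, there is a blow-up $Y_0\to Y_1$ such that the strict transform $X_0$ of $X_1$ is flat over $Y_0$. Shrink once more, so that this blow-up is an isomorphism over $Y_0^\circ$, and put $D_0:=Y_0\smallsetminus Y_0^\circ$.

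The scheme $X_0\times_{Y_0}Y$ is flat over $Y$ with integral generic fibre, so it is a $G$-variety. Its normalization $X_Y$ has fibres of dimension at most $e$ over $Y$. The open subset $X_Y^\circ:=X^\circ\times_{Y_0^\circ}(Y\smallsetminus D)$ satisfies (P1) and (P4), and its inclusion is affine. Over $Y\smallsetminus D$ its complement has fibres of dimension less than $e$, whereas all components of fibres of $X_Y\to Y$ have dimension at least $e$. This gives (P3).
\end{proof}

\subsection{The local structure of prepared varieties.}
We use two results on algebraic stacks.

\emph{Rigidification} \cite[Theorem A.1]{AOV08}. If $\cH$ is a flat, finitely presented subgroup of the inertia of an algebraic stack $\mathscr Y$ of finite type over $k$, there is an algebraic stack $\cX$ and an fppf gerbe $\mathscr Y\to\cX$ which divides each stabilizer by the corresponding fibre of $\cH$. Like every fppf gerbe, it is a smooth morphism.

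\emph{The slice theorem} \cite[Theorem 1.1]{AHR20}. Let $\cX$ be a quasi-separated algebraic stack of finite type over $k$ with affine stabilizers, and let $x\in\cX(k)$ have linearly reductive stabilizer $A$. There are an affine $A$-scheme $Z_0$, a fixed point $w\in Z_0(k)$, and an \'etale morphism $[Z_0/A]\to\cX$ which sends $w$ to $x$ and induces an isomorphism of stabilizers there.

\begin{theorem}\label{thm:local}
Let $X$ be prepared over $(Y,D)$. Then $X^\circ\subset X$ is a toroidal embedding, and $\pi$ is log smooth.
\end{theorem}

\begin{proof}
Fix $x\in X(k)$, with orbit $O$. Put $K:=k(X)$ and $F:=k(Y)=K^G$.

\emph{Step 1: a chart with a torus action.} Let $\cX$ be the rigidification of $[X/G]$ along $\cH$. The morphism $X\to\cX$ is smooth and surjective, so $\cX$ is normal, and $\pi$ factors through it. Since $\cH$ is closed, the diagonal of $\cX$ is separated and of finite type. The stabilizers of $\cX$ are affine. The one at the image of $x$ is $A:=G_x/\cH_x$, which is diagonalizable by Lemma \ref{lem:limit} and Theorem \ref{thm:rigid}.

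The surjection $G\times X^\circ\to X^\circ\times_{Y^\circ}X^\circ$ is a morphism of smooth varieties with equidimensional fibres, so it is flat. Hence $[X^\circ/G]$ is a gerbe over $Y^\circ$, and the image $\cX^\circ$ of $X^\circ$ in $\cX$ is isomorphic to $Y^\circ$.

Apply the slice theorem at $x$, embed $A$ in a torus $S$, and let $Z$ be the connected component of $w$ in $S\times^AZ_0$. We obtain an \'etale morphism
\[
f:[Z/S]\longrightarrow\cX,
\]
where $Z$ is affine and the orbit $Sw\cong S/A$ is closed. As $Z\to\cX$ is smooth, $Z$ is a normal variety.

The morphism $f$ is representable. Indeed, its relative inertia pulls back to a closed subgroup scheme $J\subset S\times Z$, \'etale over $Z$ and trivial at $w$. Every subgroup of a split torus is defined over $k$, so the generic fibre of $J$ comes from a subgroup $J_0\subset S$. Taking closures gives $J_0\times Z\subset J$. Hence $J_0$ is trivial, and so is the separated \'etale group scheme $J$.

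The algebraic space $V:=X\times_{\cX}Z$ is smooth over $X$, with $x$ in its image, and is smooth and surjective over $Z$. Let $Z^\circ\subset Z$ be the preimage of $\cX^\circ$. Then $[Z^\circ/S]$ is an algebraic space \'etale over $Y^\circ$. In particular $\dim Z=c+\dim S$, and $k(Z)^S$ is finite and separable over $F$. Transferring (P2) and (P3) through $V$, we find that:
\begin{enumerate}
\item[(a)] the fibres of $Z\to Y$ have dimension at most $\dim S$;
\item[(b)] $Z^\circ$ is affine, and every prime divisor of $Z$ disjoint from $Z^\circ$ dominates $Y$ or lies over $D$.
\end{enumerate}

Let $Q:=\Spec k[Z]^S$, and let $q\in Q$ be the image of $w$. We have $\dim Q\leq c$, so all fibres of the surjection $Z\to Q$ have dimension at least $\dim S$. By (a), $Q\to Y$ is quasi-finite, and $Z\to Q$ has fibres of pure dimension $\dim S$. Consequently every prime divisor of $Z$ dominates $Q$ or a prime divisor of $Q$, and every prime divisor of $Q$ arises in this way. Finally, $k(Z)^S$ is algebraic over $k(Q)$ and $Z$ is normal, so $F':=k(Q)$ equals $k(Z)^S$.

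\emph{Step 2: $Q\to Y$ is \'etale at $q$.} The variety $Q$ is normal and $Y$ is smooth. By Zariski--Nagata purity, it suffices to show that $F'/F$ is unramified at each prime divisor $\Delta\subset Q$ through $q$.

Let $\eta$ be the generic point of $O$, and $R$ the henselization of $\OO_{X,\eta}$. Since $f$ is an isomorphism on stabilizers at $w$, the \'etale morphism $W:=X\times_{\cX}[Z/S]\to X$ has a section over $O$ lying above $w$. This section extends to $\Spec R\to W$. Composing with $W\to Q$ gives a local inclusion $\OO_{Q,q}\subset R$ over $Y$.

Let $E\subset Z$ be a prime divisor dominating $\Delta$. It is $S$-stable, so its image is closed and contains $q$. Hence $E$ contains $Sw$, the unique closed orbit over $q$. As $W\to[Z/S]$ is smooth, the preimage of $[E/S]$ in $\Spec R$ is non-empty of pure codimension one. Let $\mathfrak p$ be one of its generic points. It lies over the generic point of $\Delta$, and over the generic point of a prime divisor $E_0\supset O$ of $X$. This divisor is a component of the preimage of a divisor of $Y$, so it is $G$-stable.

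The prime $\mathfrak p$ is a branch of $E_0$ at $\eta$. It corresponds to a point $\eta_1$ over $\eta$ of the normalization $E_0^\nu$, in the sense that $\mathfrak p$ is the kernel of $R\to\OO^h_{E_0^\nu,\eta_1}$. The closure of $\eta_1$ is $G$-stable. Choose an invariant valuation $\bar v$ of $k(E_0)$ centred at $\eta_1$. If $\eta_1$ is the generic point, take the trivial valuation; otherwise take a prime divisor over $\eta_1$ in the normalized blow-up of its closure. Let $v$ be the composite of $\ord_{E_0}$ and $\bar v$. Its valuation ring $\OO_v$ is $G(k)$-stable. The action of $G(k)$ on its value group $\Z$ or $\Z^2$ is trivial, because $\GL_2(\Z)$ is residually finite. So $v$ is invariant.

The local inclusion $\OO_{X,\eta}\subset\OO_v$ extends to an inclusion $R\subset\OO_v^h$. Let $\mathfrak q$ be the prime of height one of $\OO_v^h$. The map $R\to\OO_v^h/\mathfrak q=\OO^h_{\bar v}$ factors through the inclusion $\OO^h_{E_0^\nu,\eta_1}\subset\OO^h_{\bar v}$, so $\mathfrak q\cap R=\mathfrak p$. Thus $F'\subset K^h$, and $\ord_\Delta$ is a coarsening of the valuation induced on $F'$. By Proposition \ref{prop:hensel}, $F'/F$ is unramified at $\Delta$.

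\emph{Step 3: the toric model.} We may replace $Q$ by an affine neighbourhood of $q$, and $Z$ by its preimage. So we assume that $Q\to Y$ is \'etale, and that the preimage $D_Q$ of $D$ has prime components $\mathrm{div}(y_1),\dots,\mathrm{div}(y_r)$, where $y=(y_i):Q\to\A^r$ is smooth.

The torus $S$ acts on the affine variety $Z^\circ$ with trivial stabilizers, so $Z^\circ$ is an $S$-torsor over the affine variety $Q':=\Spec k[Z^\circ]^S$. The morphism $Q'\to Q\smallsetminus D_Q$ is \'etale and birational, hence an open immersion. By (b), its image contains all points of codimension one. Both varieties are affine and normal, so $Q'=Q\smallsetminus D_Q$. Line bundles on $Q'$ extend to the smooth variety $Q$. After shrinking $Q$ again, we therefore have $Z^\circ=(Q\smallsetminus D_Q)\times S$.

Let $\Lambda$ be the character lattice of $S$, and let $E_1,\dots,E_s$ be the prime divisors of $Z$ disjoint from $Z^\circ$. Define linear forms on $\Lambda\oplus\Z^r$ by
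\[
n_j(m,a):=\ord_{E_j}(y^a\chi^m),
\]
and let $P$ be the monoid on which all $n_j$ are non-negative. Every non-zero homogeneous element of $k[Z^\circ]$ can be written as $hy^a\chi^m$, with $h\in k[Q]$ divisible by no $y_i$. Each $E_j$ dominates $Q$ or a component of $D_Q$, so $\ord_{E_j}(h)=0$. By normality, $hy^a\chi^m\in k[Z]$ if and only if $(m,a)\in P$.

Each $n_j$ involves at most one of the coordinates $a_i$, with a positive coefficient, and each $a_i$ occurs in some $n_j$. For fixed $m$, the set of $a$ with $(m,a)\in P$ is therefore empty or a translate of $\Z_{\geq0}^r$. Comparing graded pieces gives $k[Z]=k[Q]\otimes_{k[y]}k[P]$, that is,
\begin{equation}\label{eq:model}
Z\cong Q\times_{\A^r}X_P,\qquad X_P:=\Spec k[P].
\end{equation}
Here $X_P$ is a toric variety with open torus $S\times\Gm^r$, and $Z^\circ$ is the preimage of this torus. This is the local model attached in \cite[Section 3.2]{MN26} to a polyhedral divisor supported on $D_Q$.

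\emph{Step 4: descent to $X$.} By \eqref{eq:model}, we have smooth morphisms $X\leftarrow V\to X_P$, under which $X^\circ$ and the open torus have the same preimage. Let $u\in V(k)$ lie over $x$. Passing to an open subset of $X_P$ and projecting away a torus factor, we may replace $X_P$ near $u$ by an affine toric variety $X_\tau$ such that $u$ maps to the fixed point.

\'Etale locally, $(V,u)$ is $(X\times\A^l,(x,0))$, and every branch of the boundary at $u$ contains $\{x\}\times\A^l$. These branches are the preimages of the toric divisors of $X_\tau$, whose intersection is the fixed point. So $\{x\}\times\A^l$ is contracted to that point. The coordinates of $\A^l$ therefore have independent differentials on the fibre of $V\to X_\tau$ at $u$. It follows that $X\times\{0\}\to X_\tau$ is smooth at $u$. Hence $X^\circ\subset X$ is toroidal at $x$.

Finally, $X_P\to\A^r$ is log smooth, because $\Z^r$ is a direct summand of $\Lambda\oplus\Z^r$. By \eqref{eq:model} and Step 2, so are $Z\to Y$ and $V\to Y$. The pull-back of logarithmic cotangent vectors from $Y$ to $V$ is thus injective at $u$. It factors through $X$, so $\pi$ is log smooth at $x$.
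\end{proof}

\subsection{Proof of the main results.}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Take $Y_0$, $D_0$ and $X_Y$ from Proposition \ref{prop:prepare}. The morphism $X_Y\to X$ is a projective equivariant alteration, with the required function field. By Theorem \ref{thm:local}, $X_Y^\circ\subset X_Y$ is a toroidal embedding, log smooth over $(Y,D)$. Let $X'\to X_Y$ be given by Proposition \ref{prop:toroidal}, and put $D':=X'\smallsetminus X_Y^\circ$. Then (1) and (2) hold, and (3) holds because $X'\to X_Y$ is log \'etale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $Y_0$ is projective of dimension at most three. It has a projective resolution, by \cite{Lip78} in dimension two and by the main theorem of \cite{CP09} in dimension three. By embedded resolution of closed subsets of dimension at most two \cite[Corollary 0.4]{CJS09}, a further projective birational morphism from a smooth variety turns the preimage of $D_0$ into a simple normal crossing divisor. Now apply Theorem \ref{thm:transfer}.
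\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alt}]
By \cite[Theorem 4.1]{dJ96}, there is a generically \'etale alteration $Y\to Y_0$, with $Y$ smooth and projective, such that the preimage of $D_0$ is a simple normal crossing divisor. Apply Theorem \ref{thm:transfer}.
\end{proof}

\begin{remark}
If $G$ is a torus, Theorem \ref{thm:rigid} is trivial, so the proofs are valid for $p=2$ as well. In particular, the resolutions in the main theorem of \cite{MN26} can be chosen projective, a point left open there.
\end{remark}

\section{Examples and open questions}\label{sec:ex}

\begin{example}
Let $n\geq2$, let $q>1$ be a power of $p$, and let $0\neq f\in k[t_1,t_2,t_3]$. Consider the hypersurface
\[
X:=\{x_1^qy_1+\dots+x_n^qy_n=f(t)\}\subset\A^n\times\A^n\times\A^3.
\]
Let $g\in\GL_n$ act on $x$ in the standard way, and on $y$ by the inverse transpose of the matrix $(g_{ij}^q)$. When $a:=f(t)\neq0$, the fibre over $t$ is a single orbit of dimension $2n-1$, with non-reduced stabilizer. The reduced stabilizer of $(e_n,a(e_1+e_n))$ in the upper triangular group consists of the matrices having the first row and last column of the identity. It has codimension $2n-1$, so the orbit is spherical. The variety $X$ is singular along $\{x=0,\ f=df=0\}$. A maximal torus acts on it with complexity $n+2$, while $\GL_n$ acts with complexity three. By Theorem \ref{thm:main}, $X$ has a $\GL_n$-equivariant resolution.
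\end{example}

\begin{example}\label{ex:two}
Let $p=2$ and $G=\PGL_2$. The spherical space $G/T$ is the complement of the diagonal in $\PP^1\times\PP^1$. Exchanging the factors is an equivariant automorphism of order $p$, so Theorem \ref{thm:rigid} fails.

Theorem \ref{thm:transfer} fails too. Let $C\to\PP^1$ be the double cover $t^2+t=s$, and let $X:=(\PP^1\times\PP^1\times C)/(\Z/2)$, where $\Z/2$ exchanges the first two factors and acts on $C$ by the covering involution. This is a projective $G$-variety with spherical orbits and $k(X)^G=k(s)$. The generic orbit is a form of $G/T$ over $k(s)$. Its geometric $\ell$-adic cohomology $H^2$ is a line, on which the wild inertia at $s=\infty$ acts by a non-trivial sign. On the other hand, wild inertia acts trivially on the cohomology of the interior of the generic fibre of a proper log smooth family \cite{Nak98}. So there is no $X'$ as in Theorem \ref{thm:transfer} with $\psi$ birational.
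\end{example}

\begin{remark}
Example \ref{ex:two} obstructs log smoothness, not resolution, and our method leaves Theorem \ref{thm:main} open for $p=2$. It also leaves open whether $\Psi$ can be made an isomorphism over the smooth locus. For non-spherical orbits the argument breaks down at Theorem \ref{thm:rigid}, since $G_x/\cH_x$ can then contain the additive group.
\end{remark}

\begin{thebibliography}{KKMS73}

\bibitem[AOV08]{AOV08} D.~Abramovich, M.~Olsson, A.~Vistoli, \emph{Tame stacks in positive characteristic}, Ann. Inst. Fourier 58 (2008).

\bibitem[AHR20]{AHR20} J.~Alper, J.~Hall, D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem[Ana73]{Ana73} S.~Anantharaman, \emph{Sch\'emas en groupes, espaces homog\`enes et espaces alg\'ebriques sur une base de dimension 1}, M\'em. Soc. Math. France 33 (1973).

\bibitem[BK05]{BK05} M.~Brion, S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

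\bibitem[BLV86]{BLV86} M.~Brion, D.~Luna, Th.~Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986).

\bibitem[BP87]{BP87} M.~Brion, F.~Pauer, \emph{Valuations des espaces homog\`enes sph\'eriques}, Comment. Math. Helv. 62 (1987).

\bibitem[CJS09]{CJS09} V.~Cossart, U.~Jannsen, S.~Saito, \emph{Canonical embedded and non-embedded resolution of singularities for excellent two-dimensional schemes}, arXiv:0905.2191; expanded in Lecture Notes in Math. 2270, Springer, 2020.

\bibitem[CP08]{CP08} V.~Cossart, O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I}, J. Algebra 320 (2008).

\bibitem[CP09]{CP09} V.~Cossart, O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic II}, J. Algebra 321 (2009).

\bibitem[DS99]{DS99} C.~De Concini, T.~A.~Springer, \emph{Compactification of symmetric varieties}, Transform. Groups 4 (1999).

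\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[Gro92]{Gro92} F.~Grosshans, \emph{Contractions of the actions of reductive algebraic groups in arbitrary characteristic}, Invent. Math. 107 (1992).

\bibitem[Kat89]{Kat89} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem[KKMS73]{KKMS73} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kno91]{Kno91} F.~Knop, \emph{The Luna--Vust theory of spherical embeddings}, in Proc. Hyderabad Conference on Algebraic Groups, Manoj Prakashan, 1991.

\bibitem[Kno93]{Kno93} F.~Knop, \emph{\"Uber Bewertungen, welche unter einer reduktiven Gruppe invariant sind}, Math. Ann. 295 (1993).

\bibitem[Kol07]{Kol07} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton Univ. Press, 2007.

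\bibitem[Lip78]{Lip78} J.~Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).

\bibitem[MN26]{MN26} G.~Mart\'inez-N\'u\~nez, \emph{Equivariant resolution of singularities for $T$-varieties in positive characteristic}, arXiv:2611.18258.

\bibitem[Nak98]{Nak98} C.~Nakayama, \emph{Nearby cycles for log smooth families}, Compositio Math. 112 (1998).

\bibitem[Niz06]{Niz06} W.~Nizio{\l}, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. 15 (2006).

\bibitem[PS26]{PS26} A.~Perry, S.~Schreieder, \emph{Resolution of singularities in large characteristic}, in Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[Pop86]{Pop86} V.~L.~Popov, \emph{Contractions of actions of reductive algebraic groups}, Mat. Sb. 130 (1986).

\bibitem[RG71]{RG71} M.~Raynaud, L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

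\bibitem[Sum74]{Sum74} H.~Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. 14 (1974).

\bibitem[Tan12]{Tan12} R.~Tange, \emph{On embeddings of certain spherical homogeneous spaces in prime characteristic}, Transform. Groups 17 (2012).

\bibitem[Tim11]{Tim11} D.~Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Springer, 2011.

\end{thebibliography}

\end{document}
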